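# The Batchelor scale and residual diffusivity for smooth steady flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed connected orientable Riemannian three-manifold, in particular on the flat torus, we construct a smooth time-independent incompressible flow for which the decay rate of a passive scalar tends to a finite positive limit as the diffusivity $\kappa$ tends to zero. The length scale of a generic scalar saturates at order $\sqrt\kappa$, and mixing is exponential uniformly in $\kappa$. On $\mathbb T^3$ the effective diffusivity has a positive definite limit, and generic steady sources produce the cumulative Batchelor spectrum.

## 1. Introduction

Let $u$ be a divergence-free vector field, and let $f_t=S_\kappa(t)f$ solve
$$\partial_tf_t+u\cdot\nabla f_t=\kappa\Delta f_t .$$
Write $\|\cdot\|$ for the $L^2$ norm, $L^2_0$ for the mean-zero functions, and $\mathcal H=H^1\cap L^2_0$. The decay rate is
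$$\gamma(\kappa)=-\lim_{t\to\infty}t^{-1}\log\|S_\kappa(t)\|_{L^2_0\to L^2_0}.$$

Two classical conjectures concern chaotic flows as $\kappa\to0$.

- **Batchelor scale** [Ba, MD]. The length $\|f_t\|/\|\nabla f_t\|$ saturates at order $\sqrt\kappa$, so $\gamma(\kappa)$ stays bounded away from $0$ and $\infty$.
- **Residual diffusivity** (see [IN, CIN]). The effective diffusivity of a spatially periodic flow stays bounded away from $0$ and $\infty$.

To my knowledge, neither property was known for any deterministic smooth flow on a flat torus. We construct a steady flow with both.

### Previous results

- A $\kappa$-independent upper bound on the decay rate is known for velocities that are white in time, by Chemnitz and Chemnitz [CC] and Stacy [St]. For stochastic Navier–Stokes velocities, the bound of [HPRY] diverges as $\kappa\to0$.
- Mixing uniformly in $\kappa$ is known for random flows [BBPS1]. Elgindi, Liss and Mattingly [ELM] obtained the optimal dissipation time $|\log\kappa|$ for a time-periodic Lipschitz flow.
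- Jiang and Zhang [JZ] constructed a smooth steady exponential mixer on $\mathbb T^3$ at $\kappa=0$. The general theory [CDE] then gives only $\gamma(\kappa)\gtrsim|\log\kappa|^{-2}$.
- For contact Anosov flows, the eigenvalues converge to Ruelle resonances and the gap is uniform in $\kappa$ [DZ, TZ]. There are no such flows on $\mathbb T^3$ or $S^3$.
- Residual diffusivity is known for noisy expanding Bernoulli maps [IN, CIN]. These are not invertible, so they do not come from flows.
- The cumulative Batchelor law is known for white-in-time sources [BBPS2]. Liss and Mattingly [LM] proved it at $\kappa=0$ for a Lipschitz flow and a class of deterministic sources.

### New results

**Theorem 1.** Let $M$ be a closed connected orientable Riemannian three-manifold. There are a smooth time-independent divergence-free field $u$ on $M$ and a number $\gamma_0\in(0,\infty)$ with the following properties.

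(a) $\gamma(\kappa)\to\gamma_0$ as $\kappa\to0$.

(b) There are a proper closed subspace $\mathcal N\subset\mathcal H$ and a constant $C$ such that every $f\in\mathcal H\setminus\mathcal N$ satisfies
$$\lim_{\kappa\to0}\lim_{t\to\infty}t^{-1}\log\|f_t\|=-\gamma_0,$$
and, for $0<\kappa<\kappa(f)$ and $t>t(f,\kappa)$,
$$C^{-1}\sqrt\kappa\le\frac{\|f_t\|}{\|\nabla f_t\|}\le C\sqrt\kappa .$$

(c) For each $\gamma\in(0,\gamma_0)$ there is $C$ such that, for all small $\kappa$, all $t\ge0$ and all $f\in\mathcal H$,
$$\|f_t\|_{H^{-1}}\le Ce^{-\gamma t}\|f\|_{H^1},\qquad \|f_t\|\le C\kappa^{-1}e^{-\gamma t}\|f\|.$$
The first bound also holds for $\kappa=0$.

In particular, every such $M$ carries a smooth volume-preserving exponentially mixing flow, which extends [JZ].

On $\mathbb T^3=\mathbb R^3/\mathbb Z^3$, let $\Theta_\kappa f$ be the mean-zero solution of $(u\cdot\nabla-\kappa\Delta)\Theta_\kappa f=f$. If $u$ has mean zero, its effective diffusivity is the quadratic form [MK]
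$$D_\kappa(e)=\kappa|e|^2+\kappa\|\nabla\Theta_\kappa(e\cdot u)\|^2,\qquad e\in\mathbb R^3 .$$

**Theorem 2.** For $M=\mathbb T^3$, the field of Theorem 1 has mean zero and the following hold.

(a) $D_\kappa$ converges to a finite positive definite form as $\kappa\to0$.

(b) Let $f$ lie outside a certain proper closed subspace of the real functions in $\mathcal H$. Then $\kappa\|\nabla\Theta_\kappa f\|^2$ has a positive limit, and for small $\kappa$
$$C_f^{-1}\log L\le\sum_{|k|\le L}|\widehat{\Theta_\kappa f}(k)|^2\le C_f\log L\qquad\text{whenever }C_f\le L\le\kappa^{-1/2}.$$

These are existence theorems. We do not claim that every exponentially mixing flow has these properties.

### Method

We use the idea by which Coti Zelati, Sorella and Villringer constructed a fast dynamo [CSV]. First, find an isolated eigenvalue of a phase-twisted ideal transfer operator by comparison with an explicit limit. Then show that it survives diffusion, using anisotropic norms, a Lasota–Yorke inequality and a weak–strong estimate, as in [KL]. In [CSV] the eigenvalue forces growth. Here it limits the speed of decay.

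The filling of a closed orbit in Section 2 is the one used in [JZ]. We add a branched covering and a contact time change. The time change provides smooth vector fields along the strong stable and unstable directions, so the anisotropic estimates reduce to energy estimates.

## 2. The flow

Let $A=\begin{pmatrix}2&1\\1&1\end{pmatrix}$. Choose orthonormal coordinates with $A(x,y)=(\Lambda x,\Lambda^{-1}y)$, where $\Lambda=e^\lambda=(3+\sqrt5)/2$. On
$$N=(\mathbb T^2\times\mathbb R)/\{(q,z+1)\sim(Aq,z)\}$$
the following are well defined:
$$X_0=\partial_z,\qquad E_+=e^{-\lambda z}\partial_x,\qquad E_-=e^{\lambda z}\partial_y,\qquad \Omega=dx\wedge dy,\qquad \mu_0=dz\wedge\Omega .$$
They satisfy $[X_0,E_\pm]=\mp\lambda E_\pm$.

Let $\Gamma$ be the closed orbit through $0$. Near $\Gamma$ put $e^{\lambda z}x=r\cos\theta$ and $e^{-\lambda z}y=r\sin\theta$. In the coordinates $(r,\theta,z)$,
$$
\begin{gathered}
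X_0=\partial_z+\lambda\cos2\theta\,r\partial_r-\lambda\sin2\theta\,\partial_\theta,\qquad \mu_0=r\,dr\wedge d\theta\wedge dz,\\
rE_+=\cos\theta\,r\partial_r-\sin\theta\,\partial_\theta,\qquad rE_-=\sin\theta\,r\partial_r+\cos\theta\,\partial_\theta,\\
\Omega=d\beta_0,\qquad \beta_0=\tfrac12r^2(d\theta+\lambda\sin2\theta\,dz).
\end{gathered}\tag{1}
$$

We use two facts from topology.

- Filling $N\setminus\Gamma$ so that the circles $\{r,\theta\text{ constant}\}$ bound discs gives $S^3$, and the core of the filling is the figure-eight knot (see [BW]).
- Every closed connected orientable three-manifold is a finite cover of $S^3$ branched over the figure-eight knot [HLM].

Hence there are a link $K\subset M$ and a finite covering $M\setminus K\to N\setminus\Gamma$. We lift all the objects above.

Near a component of $K$, the pair $(\theta,z)$ is defined modulo a lattice with basis $(0,k)$, $(2\pi l,j)$. A chart for the solid torus around that component is
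$$\Big(r\exp\big[\tfrac{2\pi i}{k}\big(z-\tfrac{j\theta}{2\pi l}\big)\big],\ \theta\Big)\in\mathbb C\times\mathbb R/2\pi l\mathbb Z .$$
Smooth structures on three-manifolds are unique, so we may take these charts to be smooth. In them $r^2$, $r\partial_r$, $\partial_\theta$, $\partial_z$, $d\theta$ and $r^2dz$ are smooth, and $|dz|\le C/r$. Thus everything in (1) extends smoothly across $K$, and $\mu_0$ extends as a volume form.

The form $\Omega$ is exact on $M$. Indeed, on $S^3$ it has a smooth primitive. After subtracting an exact form, this primitive equals $\beta_0+c\,d\theta$ near the knot, so its lift is smooth. Fix any smooth $\beta$ on $M$ with $d\beta=\Omega$.

We extend $r$ to $M$ by composing it with a smooth concave nondecreasing function that is the identity on $[0,3r_1]$ and constant on $[4r_1,\infty)$, where $r_1$ is small. Concavity gives $|X_0r|\le\lambda r$ everywhere.

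For $0\le\varepsilon\le\varepsilon_0$, with $\varepsilon_0$ small, define
$$\alpha=dz+\varepsilon\beta,\qquad\rho=1+\varepsilon\beta(X_0),\qquad X=X_0/\rho,\qquad\mu=\rho\mu_0=\alpha\wedge\Omega,$$
$$Z_\pm=E_\pm-\varepsilon\beta(E_\pm)X,\qquad Y_\pm=rZ_\pm,\qquad a=\lambda/\rho,\qquad b_\pm=a\mp Xr/r .$$
The objects $X,\mu,Y_\pm,a,b_\pm$ are smooth on all of $M$. Since $\iota_X\mu=\Omega$, the flow $\varphi_t$ of $X$ preserves $\mu$.

On $M\setminus K$ we have $\alpha(X)=1$, $\iota_Xd\alpha=0$ and $\alpha(Z_\pm)=0$. So $\varphi_t$ preserves $\alpha$, and $[X,Z_\pm]\in\ker\alpha$. Computing modulo $X$ gives
$$[X,Z_\pm]=\mp aZ_\pm,\qquad[\pm X,Y_\pm]=-b_\pm Y_\pm,\qquad b_\pm\ge0.\tag{2}$$
Also $\alpha([Z_+,Z_-])=-\varepsilon$, and $b_+=2a\sin^2\theta$ on $\{r\le3r_1\}$.

By Moser's theorem [Mo], a smooth family of diffeomorphisms carries $\mu$ to a constant multiple of the Riemannian volume. We pull the metric back by these diffeomorphisms and take $u=X$. The metric then depends smoothly on $\varepsilon\in[0,\varepsilon_0]$. The value $\varepsilon>0$ will be fixed in Section 6.

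**Conventions.** A constant is *uniform* if it does not depend on $\varepsilon$. Other constants, and the meaning of "$\kappa$ small", may depend on $\varepsilon$. No constant depends on $\kappa$ or $t$. We write $U(t)f=f\circ\varphi_{-t}$, $U=U(1)$, $S(t)=S_\kappa(t)$ and $S=S(1)$.

## 3. Resonances of the ideal flow

**Proposition 3.** Let $\gamma_1=\lambda/220$ and $0<\varepsilon\le\varepsilon_0$.

(i) The resolvent $\mathcal R(\zeta)=(\zeta-U)^{-1}:\mathcal H\to H^{-1}$ extends meromorphically from $|\zeta|>1$ to $|\zeta|>e^{-2\gamma_1}$. It has finitely many poles, called *resonances*, and they lie in $|\zeta|<1$.

(ii) Let $p$ be the monic polynomial whose zeros are the resonances, counted with their orders. Then
$$\|p(U)U^n\|_{\mathcal H\to H^{-1}}\le Ce^{-\gamma_1n}.\tag{3}$$

(iii) For every $\delta>0$ and all sufficiently small $\varepsilon>0$, some resonance has $|\zeta|>e^{-\delta}$.

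*Proof.* **Step 1: a piecewise affine model.** The map $A$ has a Markov partition into open rectangles with sides parallel to the axes, none containing $0$ [AW]. Lift them to the section $\Sigma=\{z=0\}\subset M\setminus K$. In translated coordinates the lifts are $R_i=I_i\times(0,m_i)$. Let $F$ be the return map.

The Markov property says that each branch $w$ of $F^n$ maps a vertical strip of full height onto a horizontal strip of full width, by
$$F^n(x,y)=(h_w^{-1}x,\ \Lambda^{-n}y+y_w),\qquad h_w'=\Lambda^{-n}.$$
The horizontal strips in a given $R_i$ are disjoint. So the corresponding numbers $y_w$ are bounded and $c\Lambda^{-n}$-separated.

On $R_i$ write $\beta=-y\,dx+dB$. The inclusion $R_i\to M$ has derivative $O(1/r)$, so $|\nabla B|\le C/r$. Straight segments in $R_i$ have bounded length in $M$, because $\theta$ varies by at most $\pi$ along a segment near each puncture. Hence $B$ is bounded.

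Put $\iota(q)=\varphi_{-\varepsilon B(q)}(q)$. Then $\iota^*\alpha=-\varepsilon y\,dx$ and $\iota\circ F=\varphi_\tau\circ\iota$, where
$$\tau=1+\varepsilon\Big(\int_0^1\beta(X_0)\,dz+B-B\circ F\Big).$$
Decrease $\varepsilon_0$ so that $1/2\le\tau\le2$. The map $(q,t)\mapsto\varphi_t\iota(q)$ identifies the suspension of $F$ under $\tau$, with measure $dx\,dy\,dt$, with $(M,\mu,\varphi_t)$ up to null sets.

Let $\tau_n=\sum_{j<n}\tau\circ F^j$. Pulling back $\alpha$ by both sides of $\iota\circ F^n=\varphi_{\tau_n}\circ\iota$ gives $d\tau_n=-\varepsilon y_w\Lambda^ndx$ on the branch $w$. Thus $\tau_n$ does not depend on $y$, and
$$(\tau_n\circ h_w)'=-\varepsilon y_w.\tag{4}$$

**Step 2: the twisted transfer operator.** Let $|\operatorname{Re}s|<\lambda/8$, so that $|e^{-s\tau}|\le\Lambda^{1/4}$. Define
$$\mathcal T_sv=(e^{-s\tau}v)\circ F^{-1},\qquad\pi v(x)=\int v(x,y)\,dy .$$
Then $\pi\mathcal T_s=\mathcal L_s\pi$, where $\mathcal L_s$ acts on functions on $I=\bigsqcup I_i$ by
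$$\mathcal L_s^n\phi=\Lambda^{-n}\sum_w(e^{-s\tau_n}\phi)\circ h_w .$$
On $I_i$ the sum runs over the branches ending in $R_i$. Both $\mathcal T_s^n$ and $\mathcal L_s^n$ have $L^2$ norm at most $C\Lambda^{n/4}$. By (4),
$$(\mathcal L_s^n\phi)'=\Lambda^{-n}\mathcal L_s^n(\phi')+s\varepsilon\Lambda^{-n}\sum_wy_w(e^{-s\tau_n}\phi)\circ h_w.\tag{5}$$
Therefore
$$\|(\mathcal L_s^n\phi)'\|\le C\Lambda^{-3n/4}\|\phi'\|+C|s|\Lambda^{n/4}\|\phi\|.$$
Since $H^1(I)$ embeds compactly in $L^2(I)$, Hennion's theorem [He] bounds the essential spectral radius on $H^1(I)$ by $\Lambda^{-3/4}$. So $1-\mathcal L_s$ is Fredholm of index zero. It is injective for $\operatorname{Re}s>0$, because then $\mathcal L_s^n\to0$ on $L^2$. By the analytic Fredholm theorem, $(1-\mathcal L_s)^{-1}$ is meromorphic in the strip. This holds for $\varepsilon=0$ as well.

Now let $\varepsilon>0$ and let $|\operatorname{Im}s|$ be large. We prove an estimate of Dolgopyat's type [Do] by almost orthogonality, as in [Ts], in the norm
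$$\|\phi\|_s=\|\phi\|+\|\phi'\|/(1+|s|).$$
Choose $n$ with $\Lambda^n\le|\operatorname{Im}s|<\Lambda^{n+1}$. By (4), on $I_i$ we can write
$$(e^{-s\tau_n}\phi)\circ h_w=a_w(x)e^{i\omega_wx},\qquad\omega_w=\varepsilon y_w\operatorname{Im}s,$$
where $a_w$ is a unimodular constant times $(e^{-\tau_n\operatorname{Re}s}\phi)\circ h_w$. The $\omega_w$ are $c\varepsilon$-separated, and a change of variables gives
$$\sum_w\|a_w\|_{H^1}^2\le C\Lambda^{3n/2}\|\phi\|_s^2 .$$
Extend each $a_w$ boundedly to $H^1(\mathbb R)$. Since $\sum_w(1+|\xi-\omega_w|^2)^{-1}\le C$ for all $\xi$, Plancherel and Cauchy–Schwarz give
$$\Big\|\sum_wa_we^{i\omega_wx}\Big\|^2\le C\sum_w\|a_w\|_{H^1}^2 .$$
The same bound applies to the last sum in (5). Hence $\|\mathcal L_s^n\|_s\le C\Lambda^{-n/4}\le1/2$. Also $\|\mathcal L_s^m\|_s\le C\Lambda^{m/4}$ for all $m$. Summing the Neumann series,
$$\|(1-\mathcal L_s)^{-1}\|_s\le C|s|\qquad\text{for large }|\operatorname{Im}s|.\tag{6}$$

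**Step 3: correlations.** For $f,g\in C^1(M)$, let $\widehat C_{f,g}(s)$ be the Laplace transform of $C_{f,g}(t)=\int f\,(g\circ\varphi_t)\,d\mu$. Put
$$v(q)=\int_0^{\tau(q)}e^{st}f(\varphi_t\iota q)\,dt,\qquad\tilde v(q)=\int_0^{\tau(q)}e^{-st}g(\varphi_t\iota q)\,dt .$$
Splitting according to the number of returns gives, for $\operatorname{Re}s>0$,
$$\widehat C_{f,g}(s)=H(s)+\sum_{n\ge0}\int_\Sigma(\mathcal T_s^nv)\,\tilde v .$$
Here $H$ is entire and is bounded in the strip by $C\|f\|_\infty\|g\|_\infty$.

On each branch of $F$ we have $|v|+r|\nabla v|\le C\|f\|_{C^1}$. Since $1/r$ is integrable, $v$ is bounded in $L^\infty\cap BV$. The same holds for $\tilde v$.

Let $P_j$ average in $x$ over the vertical strips of $F^j$, and let $\tilde P_l$ average in $y$ over the horizontal strips of $F^l$. With $P_{-1}=\tilde P_{-1}=0$, put
$$v_j=(P_j-P_{j-1})v,\qquad\tilde v_l=(\tilde P_l-\tilde P_{l-1})\tilde v .$$
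The Poincaré inequality in $L^1$, interpolated with the $L^\infty$ bound, gives
$$\|v_j\|\le C\Lambda^{-j/2}\|f\|_{C^1},\qquad\|\tilde v_l\|\le C\Lambda^{-l/2}\|g\|_{C^1}.$$

Set $\phi_j=\mathcal L_s^j\pi v_j$ and $\psi_l=e^{-s\tau_l}\,\tilde v_l\circ F^l$. The function $\psi_l$ depends only on $x$, and $(\pi v_j)\circ h_w$ is constant for each branch $w$ of $F^j$. Hence
$$\|\phi_j\|_s\le C\Lambda^{-j/4}\|f\|_{C^1},\qquad\|\psi_l\|\le C\Lambda^{-l/4}\|g\|_{C^1}.$$
For $n\ge j+l$ we have $\int_\Sigma(\mathcal T_s^nv_j)\tilde v_l=\int_I\psi_l\,\mathcal L_s^{n-j-l}\phi_j$. Therefore
$$\widehat C_{f,g}(s)=H(s)+\sum_{j,l\ge0}\Big[\sum_{n<j+l}\int_\Sigma(\mathcal T_s^nv_j)\tilde v_l+\int_I\psi_l\,(1-\mathcal L_s)^{-1}\phi_j\Big].\tag{7}$$
This series converges geometrically wherever $1-\mathcal L_s$ is invertible, so it continues $\widehat C_{f,g}$ meromorphically to the strip. The constants in this step are uniform for $0\le\varepsilon\le\varepsilon_0$.

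**Step 4: proof of (i) and (ii).** By (6), $(1-\mathcal L_s)^{-1}$ has finitely many poles $s_k$ with $\operatorname{Re}s_k\ge-\lambda/9$. Let $n_k$ be their orders. Choose a pole-free vertical line with real part in $[-\lambda/9,-\lambda/10]$. On this line, and for large $|\operatorname{Im}s|$, (6) and (7) give
$$|\widehat C_{f,g}(s)|\le C(1+|s|)\|f\|_{C^1}\|g\|_{C^1}.$$
Integration by parts in time gives
$$\widehat C_{f,g}(s)=\sum_{k<3}\frac{\int f\,(1+X)^kg\,d\mu}{(s+1)^{k+1}}+\frac{\widehat C_{f,(1+X)^3g}(s)}{(s+1)^3}.$$
We invert the Laplace transform and shift the contour in the last term to the chosen line. This yields
$$C_{f,g}(t)=\sum_kc_k(t)e^{s_kt}+O\big(e^{-\lambda t/10}\|f\|_{H^6}\|g\|_{H^6}\big),$$
where $c_k$ is a polynomial of degree less than $n_k$.

Let $p_0(\zeta)=\prod_k(\zeta-e^{s_k})^{n_k}$. Applied to the unit time shift, $p_0$ annihilates the finite sum. Now take $f,g\in H^1$ and truncate both at frequency $L=e^{\lambda n/110}$. We obtain
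$$|\langle p_0(U)U^nf,g\rangle|\le C(L^{-1}+L^{10}e^{-\lambda n/10})\|f\|_{H^1}\|g\|_{H^1}\le Ce^{-2\gamma_1n}\|f\|_{H^1}\|g\|_{H^1}.$$

For every polynomial $q$ and $|\zeta|>1$,
$$q(\zeta)\mathcal R(\zeta)=\frac{q(\zeta)-q(U)}{\zeta-U}+\sum_{n\ge0}\zeta^{-n-1}q(U)U^n,\tag{8}$$
where the quotient is a polynomial in $\zeta$ and $U$. Taking $q=p_0$ gives the meromorphic extension, with finitely many poles. Taking $q=p$ and applying Cauchy's estimate on $|\zeta|=e^{-\gamma_1}$ gives (3).

Since $U$ is unitary, a resonance with $|\zeta|=1$ would be a simple pole whose residue is a nonzero eigenprojection on $L^2_0$. Suppose then that $Uf=\zeta f$. For $\phi\in C_c^\infty(M\setminus K)$ we have $\|f-\zeta^{-n}U^n\phi\|=\|f-\phi\|$. By (2), $\|Z_\pm U^n\phi\|\to0$ as $n\to\pm\infty$. Letting $\phi\to f$ shows that $Z_\pm f=0$ as distributions on $M\setminus K$. The fields $Z_+$, $Z_-$ and $[Z_+,Z_-]$ span the tangent space, and $M\setminus K$ is connected. So $f$ is constant, and no such resonance exists.

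**Step 5: proof of (iii).** We may assume $\delta<\gamma_1$. At $\varepsilon=0$ the functions $e^{\pm2\pi iz}$ are eigenfunctions of the flow. Fix a smooth real $f$ that is not orthogonal to them. By the spectral theorem, $\widehat C_{f,f}$ has a simple pole at $2\pi i$ with nonzero residue.

Choose a circle about $2\pi i$, of radius less than $\delta/2$, that encloses no other pole and on which $1-\mathcal L_s$ is invertible for $\varepsilon=0$. The operator $\mathcal L_s$ on $H^1(I)$ is norm continuous in $(s,\varepsilon)$. So each term of (7) is continuous in $\varepsilon$, and the series converges uniformly on the circle for small $\varepsilon$. Hence $\oint\widehat C_{f,f}\,ds\ne0$ for small $\varepsilon>0$.

If there were no resonance with $|\zeta|>e^{-\delta}$, Cauchy's estimate would give $\|U(t)\|_{\mathcal H\to H^{-1}}\le Ce^{-\delta t/2}$. Then $\widehat C_{f,f}$ would be holomorphic inside the circle, a contradiction. ∎

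## 4. Anisotropic estimates uniform in the diffusivity

The standard energy estimates are
$$\tfrac d{dt}\|f_t\|^2=-2\kappa\|\nabla f_t\|^2,\qquad\|\nabla f_t\|\le e^{Ct}\|\nabla f\|,\qquad\|Sf\|_{H^1}\le C\kappa^{-1/2}\|f\|.\tag{9}$$
The third follows from the first two. They also hold for $S(t)^*$, which is the semigroup with drift $-X$. Duhamel's formula
$$\langle(S(t)-U(t))f,g\rangle=-\kappa\int_0^t\langle\nabla f_s,\nabla U(t-s)^*g\rangle\,ds$$
gives
$$\|(S(t)-U(t))f\|_{H^{-1}}\le Ce^{Ct}\sqrt\kappa\,\|f\|.\tag{10}$$

The hyperbolic structure degenerates on $K$. Two weights control this degeneration.

**Lemma 4.** There are uniform constants $\nu>0$ and $\sigma\in(0,1/4]$ such that, for small $\kappa$, there are smooth weights $V$ on $M$ and $W$ on $\{r\le3r_1\}$ with
$$(\kappa\Delta\pm X-2b_\pm)V\le-\nu V,\qquad c\le V\le C\kappa^{-1},$$
$$(\kappa\Delta+X)W\le-\nu W,\qquad\kappa|\nabla W|\le CW,$$
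$$c(r^2+\kappa)^{-\sigma}\le W\le C\min\{\kappa^{-1},|r\cos\theta|^{-1/2}\}.$$

*Proof.* All constants in this proof are uniform. Let $m$ be either $r^2$ on $M$ or $\cos^2\theta$ on $\{r\le3r_1\}$. In both cases $|\nabla m|^2\le Cm$ and $\Delta m\ge c-Cm$. For a large constant $R$, put
$$\ell=\log(m+R\kappa),\qquad h=\frac m{m+R\kappa}\in[0,1].$$
Then
$$\kappa|\nabla\ell|^2\le C,\qquad\kappa\Delta\ell\ge\frac cR(1-h)-C\Big(\kappa+\frac1R\Big)h .$$
Fix $R$ so large that, for small $\kappa$ and some $c_1>0$,
$$\kappa\Delta\ell+2ah\ge c_1.\tag{11}$$

Write $\ell_1$ for the function obtained from $m=r^2$. Then $\pm X\ell_1=2h(a-b_\pm)$, so (11) gives
$$(\kappa\Delta\pm X)\ell_1+2b_\pm\ge c_1 .$$

Write $\ell_2$ for the function obtained from $m=\cos^2\theta$. By (1), $X\ell_2=2hb_+$. Where $\cos^2\theta\le1/2$ we have $b_+\ge a$, and (11) applies. Where $\cos^2\theta\ge1/2$ we have $h\ge1/2$ and $\kappa\Delta\ell_2=O(\kappa)$. Since $b_+$ is bounded, in both regions
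$$(\kappa\Delta+X)\ell_2\ge c_2b_+-C\kappa .$$
Thus $\ell_3=\ell_1+(2/c_2)\ell_2$ satisfies $(\kappa\Delta+X)\ell_3\ge c_1/2$.

Set $V=e^{-\sigma\ell_1}$ and $W=e^{-\sigma\ell_3}$. For small $\sigma$, all the claims follow from $b_\pm\ge0$ and the identity
$$(\kappa\Delta\pm X)e^{-\sigma\ell}=\big(-\sigma(\kappa\Delta\pm X)\ell+\sigma^2\kappa|\nabla\ell|^2\big)e^{-\sigma\ell}.\qquad∎$$

Define the anisotropic norms
$$\|f\|_\pm=\|f\|+\|Y_\pm f\|,\qquad\|f\|_*=\|f\|_++\|(r^2+\kappa)^{-\sigma/2}f\|.$$
By (2), for $t\ge0$,
$$\|U(t)f\|_+\le\|f\|_+,\qquad\|U(t)^*g\|_-\le\|g\|_-.\tag{12}$$
Since $|Xr|\le Cr$, we also have $\|Uf\|_*\le C\|f\|_*$.

**Proposition 5.** Let $\kappa$ be small and put $t_0=\lceil4\nu^{-1}|\log\kappa|\rceil$. Then
$$\|S(t)f\|_*\le C\|f\|_{H^1}\qquad(0\le t\le\kappa^{-1}),$$
$$\|S(t)f\|_*+\|S(t)^*f\|_-\le C\|f\|\qquad(t_0\le t\le\kappa^{-1}).$$

*Proof.* By density we may take $f$ smooth. By (2), $w=Y_+f_t$ solves
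$$\partial_tw=(\kappa\Delta-X-b_+)w+\kappa[Y_+,\Delta]f_t .$$
Write $w=w_0+w_1$, where $w_0$ solves the homogeneous equation and $w_1(0)=0$.

The norm $\|w_0\|$ is nonincreasing. Moreover
$$\tfrac d{dt}\int|w_0|^2V\le\int|w_0|^2(\kappa\Delta+X-2b_+)V\le-\nu\int|w_0|^2V .$$

The operator $[Y_+,\Delta]$ has order two, has smooth coefficients and annihilates constants. So $|\langle[Y_+,\Delta]f_t,w_1\rangle|\le C\|\nabla f_t\|\|w_1\|_{H^1}$, and
$$\tfrac d{dt}\|w_1\|^2\le\kappa\|w_1\|^2+C\kappa\|\nabla f_t\|^2 .$$
By (9), $\|w_1\|\le C\|f\|$ for $t\le\kappa^{-1}$. For these times we have proved the Lasota–Yorke inequality
$$\|Y_+S(t)f\|\le\min\{1,C\kappa^{-1/2}e^{-\nu t/2}\}\|Y_+f\|+C\|f\|.\tag{13}$$
In particular $\|f_t\|_+\le C\|f\|_{H^1}$. Applying (13) to $Sf$ and using (9) gives $\|f_t\|_+\le C\|f\|$ for $t\ge t_1:=1+2\nu^{-1}|\log\kappa|$. The same argument with $(-X,Y_-,b_-)$ proves the bound for $S(t)^*$.

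It remains to bound the weighted term. Let $\chi(r)$ be a cutoff equal to $1$ for $r\le r_1$ and to $0$ for $r\ge2r_1$. By Lemma 4,
$$(\kappa\Delta+X)(\chi W)\le-\nu\chi W+C\,1_{\{r_1\le r\le2r_1\}}|\cos\theta|^{-1/2}.$$
On $\{\cos\theta=0\}$ we have $Y_+\theta=-\sin\theta\ne0$, so $Y_+$ is transverse to this surface. The one-dimensional Sobolev inequality along the flow lines of $Y_+$ therefore gives
$$\int_{\{r_1\le r\le2r_1\}}|f_t|^2|\cos\theta|^{-1/2}\le C\|f_t\|_+^2 .$$
Hence $J(t)=\int|f_t|^2\chi W$ satisfies $J'\le-\nu J+C\|f_t\|_+^2$.

For the first claim, use $J(0)\le\|f\|_{L^6}^2\|\chi W\|_{L^{3/2}}\le C\|f\|_{H^1}^2$. For the second, use $J(t_1)\le C\kappa^{-1}\|f\|^2$ and $t_0-t_1\ge\nu^{-1}|\log\kappa|$. ∎

## 5. Diffusion as a weak perturbation

From now on $\varepsilon>0$. The contact structure makes the high frequencies of a $Y_+$-regular function almost orthogonal to every $Y_-$-regular function.

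**Lemma 6.** For $f,g\in H^1$ and $0<\delta<r_1$,
$$|\langle f,g\rangle|\le C\big(\|1_{\{r\le2\delta\}}f\|+\delta\|f\|_++\delta^{-7}\|f\|_{H^{-1}}\big)\|g\|_- .$$

*Proof.* **A model estimate.** Let $\phi,\psi$ be functions of $(x,y,t)\in\mathbb R^3$ supported in a fixed slab $|x|\le C$. We claim that, for $L\ge1$,
$$|\langle\phi,\psi\rangle|\le CL^{-1/2}\big(\|\phi\|+\|\partial_x\phi\|\big)\big(\|\psi\|+\|(\partial_y-\varepsilon x\partial_t)\psi\|\big)+CL\|\phi\|_{H^{-1}}\|\psi\|.\tag{14}$$
Take the Fourier transform in $(y,t)$, with dual variable $\xi=(\xi_2,\xi_3)$. Put $m=(1+(\xi_2-\varepsilon x\xi_3)^2)^{1/2}$. Then
$$\int_{|x|\le C}m^{-2}\,dx\le C(1+|\xi|)^{-1}.$$
For each $\xi$ it follows that
$$\int|\hat\phi\,\hat\psi|\,dx\le\sup_x|\hat\phi|\int|\hat\psi|\,dx\le C(1+|\xi|)^{-1/2}\|\hat\phi\|_{H^1_x}\|m\hat\psi\|_{L^2_x}.$$
This bounds the contribution of $|\xi|\ge L$. For $|\xi|<L$, take the Fourier transform in $x$ as well. The $x$-frequencies above $L$ contribute at most $L^{-1}\|\partial_x\phi\|\|\psi\|$. The remaining frequencies contribute at most $CL\|\phi\|_{H^{-1}}\|\psi\|$. This proves (14).

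**Charts.** Cover $M\setminus K$ by finitely many lifts of sets $D\times J$. Here $J$ is a short $z$-interval and $D$ is a small convex open set containing no lattice point. Near $K$ we take $D$ to be a sector with vertex $0$.

Choose subordinate functions $\chi_i$ with $\sum\chi_i^2=1$ that depend only on $(\theta,z)$ near $K$. Multiply them by a cutoff in $r/\delta$ that vanishes for $r\le\delta$ and equals $1$ for $r\ge2\delta$. The resulting functions $\chi_{i,\delta}$ have compact support in the charts and satisfy
$$|Y_\pm\chi_{i,\delta}|\le C,\qquad|\nabla\chi_{i,\delta}|\le C/\delta .$$

On each chart write $\beta=x\,dy+d\tilde B$ and put $t=z+\varepsilon\tilde B$. Then $\alpha=dt+\varepsilon x\,dy$. Since $Xx=Xy=0$ and $Xt=1$, the functions $(x,y,t)$ are coordinates. In them
$$\mu=dx\,dy\,dt,\qquad Z_+=e^{-\lambda z}\partial_x,\qquad Z_-=e^{\lambda z}(\partial_y-\varepsilon x\partial_t).$$
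In the metric of $M$ we have $|dx|+|dy|+|dt|\le C/r$.

Apply (14) to $\phi=\chi_{i,\delta}f$ and $\psi=\chi_{i,\delta}g$. The two brackets are at most $C\delta^{-1}\|f\|_+$ and $C\delta^{-1}\|g\|_-$. By duality, $\|\phi\|_{H^{-1}(\mathbb R^3)}\le C\delta^{-1}\|f\|_{H^{-1}}$. Take $L=\delta^{-6}$ and sum over $i$. The part of $\langle f,g\rangle$ removed by the cutoff is at most $\|1_{\{r\le2\delta\}}f\|\|g\|$. ∎

**Proposition 7.** Put $\eta=\sigma/16$. For small $\kappa$ and $n\le(2\kappa)^{-1}$,
$$\|S^n-U^n\|_{H^1\to H^{-1}}\le Cn\kappa^\eta,\qquad\|S^{t_0}(S^n-U^n)S^{t_0}\|_{L^2\to L^2}\le Cn\kappa^\eta.\tag{15}$$

*Proof.* By Proposition 5, it suffices to show that $|\langle(S^n-U^n)f,g\rangle|\le Cn\kappa^\eta$ whenever $\max_{j\le n}\|S^jf\|_*\le1$ and $\|g\|_-\le1$. We have
$$\langle(S^n-U^n)f,g\rangle=\sum_{j<n}\langle d_j,(U^*)^{n-1-j}g\rangle,\qquad d_j=(S-U)S^jf .$$
Here $\|d_j\|_*\le C$, and $\|d_j\|_{H^{-1}}\le C\sqrt\kappa$ by (10). Take $\delta=\kappa^{1/16}$. Then $\|1_{\{r\le2\delta\}}d_j\|\le C\delta^\sigma$ and $\delta^{-7}\sqrt\kappa=\delta$. By Lemma 6 and (12), each term is at most $C\delta^\sigma=C\kappa^\eta$. ∎

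## 6. Proof of Theorem 1

In this section all operators act on mean-zero functions.

Let $n=\lceil2\gamma_1^{-1}|\log\kappa|\rceil$ and $T=2t_0+n$. By (3) and (9),
$$\|S^{t_0}p(U)U^nS^{t_0}\|\le C\kappa^{-1}e^{-\gamma_1n}\le C\kappa .$$
Together with (15), this gives the key estimate
$$\|p(S)S^T\|_{L^2\to L^2}\le C\kappa^\eta|\log\kappa|.\tag{16}$$

For small $\kappa$ we have $T\le A_0|\log\kappa|$, where $A_0=8/\nu+2/\gamma_1+1$. Put
$$\gamma_*=\min\{\gamma_1/2,\ \eta/(4A_0)\}.$$
This constant does not depend on $\varepsilon$. By Proposition 3(iii), we can therefore **fix $\varepsilon>0$ so that some resonance has $|\zeta|>e^{-\gamma_*}$.** Let $e^{-\gamma_0}$ be the largest modulus of a resonance. Then $0<\gamma_0<\gamma_*$.

**Lemma 8.** Let $\mathcal D$ be a compact subset of $\{e^{-\gamma_*}\le|\zeta|\le1\}$ containing no resonance. For small $\kappa$, the operator $S$ has no spectrum in $\mathcal D$. Uniformly on $\mathcal D$,
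$$\|(\zeta-S)^{-1}\|_{L^2\to L^2}\le\kappa^{-1},\qquad\|(\zeta-S)^{-1}-\mathcal R(\zeta)\|_{\mathcal H\to H^{-1}}\to0\quad(\kappa\to0).$$

*Proof.* Put $q(\zeta)=p(\zeta)\zeta^T$ and $Q(\zeta,\xi)=(q(\zeta)-q(\xi))/(\zeta-\xi)$. For $|\zeta|\le1$, $Q$ is a polynomial in $\xi$ of degree $O(|\log\kappa|)$ with bounded coefficients. On $\mathcal D$ we have $|q(\zeta)|\ge c\kappa^{\eta/4}$.

Since $(\zeta-S)Q(\zeta,S)=q(\zeta)-q(S)$, estimate (16) shows that $\zeta-S$ is invertible and that
$$(\zeta-S)^{-1}=\frac{Q(\zeta,S)}{q(\zeta)}+O_{L^2\to L^2}\big(\kappa^{\eta/2}|\log\kappa|^2\big).\tag{17}$$
This gives the first bound.

By (15), replacing $Q(\zeta,S)$ with $Q(\zeta,U)$ in (17) costs $O(\kappa^{3\eta/4}|\log\kappa|^2)$ in the norm $\mathcal H\to H^{-1}$. Finally, (8) and (3) give
$$\mathcal R(\zeta)-\frac{Q(\zeta,U)}{q(\zeta)}=\frac1{p(\zeta)}\sum_{j\ge T}\zeta^{-j-1}p(U)U^j=O(e^{-\gamma_1T/2}).\qquad∎$$

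**Proof of (c).** Apply Lemma 8 to $\mathcal D=\{e^{-\gamma}\le|\zeta|\le1\}$. Since $S$ is a contraction, its spectrum lies in $|\zeta|<e^{-\gamma}$, and
$$S^j=\frac1{2\pi i}\oint_{|\zeta|=e^{-\gamma}}\zeta^j(\zeta-S)^{-1}\,d\zeta .$$
This gives both estimates at integer times, and (9) extends them to all times. For $\kappa=0$, use $\mathcal R$ in the same formula. We also obtain $\liminf_{\kappa\to0}\gamma(\kappa)\ge\gamma_0$.

**Proof of (a) and of the limit in (b).** Let $\zeta_0$ be a resonance of modulus $e^{-\gamma_0}$ and order $k$. Put
$$\mathcal R_0=\lim_{\zeta\to\zeta_0}(\zeta-\zeta_0)^k\mathcal R(\zeta)\ne0,\qquad\mathcal N=\ker\mathcal R_0 .$$
Let $f\notin\mathcal N$. On any sufficiently small circle about $\zeta_0$, Lemma 8 gives
$$\frac1{2\pi i}\oint(\zeta-\zeta_0)^{k-1}(\zeta-S)^{-1}f\,d\zeta\longrightarrow\mathcal R_0f\ne0 .$$
So for small $\kappa$, the compact operator $S$ has an eigenvalue inside the circle whose Riesz projection does not annihilate $f$. Consequently $\lim_j\|S^jf\|^{1/j}$ exists and equals the largest modulus of an eigenvalue with that property. The circle can be arbitrarily small, so with (c) this proves both limits.

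**Proof of the length-scale bounds in (b).** Choose $\gamma'\in(\gamma_0,\gamma_*)$ with no resonance on $|\zeta|=e^{-\gamma'}$. Let $\Pi$ be the Riesz projection of $S$ for the annulus $e^{-\gamma'}<|\zeta|<1$.

Multiply (17) by $p(\zeta)$ and integrate over the boundary of the annulus. The main term $\zeta^{-T}Q(\zeta,S)$ is holomorphic in the annulus, so it contributes nothing. Hence $\|p(S)\Pi\|\to0$ as $\kappa\to0$.

For $f\notin\mathcal N$ and small $\kappa$, the solution $f_t$ decays at a rate less than $\gamma'$. So $\|(1-\Pi)f_t\|/\|f_t\|\to0$ as $t\to\infty$. Thus, for any prescribed $\delta>0$,
$$\|p(S)f_t\|\le\delta\|f_t\|\qquad\text{for small }\kappa\text{ and large }t.\tag{18}$$

Since $p(0)\ne0$, (18) with $\delta\le|p(0)|/2$ gives $\|f_t\|\le C\|f_{t+1}\|$. By (9),
$$\sqrt\kappa\,\|\nabla f_{t+1}\|\le C\|f_t\|\le C\|f_{t+1}\|.$$

All zeros of $p$ lie in the open unit disc, so the remainder of $\zeta^m$ modulo $p$ tends to zero as $m\to\infty$. Fix $m$ so that the absolute values of its coefficients sum to at most $1/4$. For small $\delta$, (18) then gives $\|f_{t+m}\|\le\frac12\|f_t\|$. By (9),
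$$\tfrac34\|f_t\|^2\le2\kappa\int_t^{t+m}\|\nabla f_s\|^2\,ds\le C\kappa\|\nabla f_t\|^2 .$$
This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

For real $f\in\mathcal H$ we have $\Theta_\kappa f=\int_0^\infty S_\kappa(t)f\,dt$. The same integral defines $\Theta_0f\in H^{-1}$. Use (10) for $t\le c|\log\kappa|$ and Theorem 1(c) for later times. This gives, for some $c_0>0$,
$$\|\Theta_\kappa f-\Theta_0f\|_{H^{-1}}\le C\kappa^{c_0}\|f\|_{H^1}.\tag{19}$$
Therefore
$$\kappa\|\nabla\Theta_\kappa f\|^2=\langle\Theta_\kappa f,f\rangle\longrightarrow G(f):=\int_0^\infty\langle U(t)f,f\rangle\,dt .$$
The quadratic form $G$ is continuous and nonnegative. Put $v_t=\int_0^tU(s)f\,ds$. The correlation $\langle U(s)f,f\rangle$ is even in $s$ and decays exponentially, so for $t>0$
$$\|v_{\pm t}\|^2=2tG(f)+O(1),\qquad\langle\Theta_0f,v_t\rangle=2tG(f)+O(1).\tag{20}$$

**Proof of (a).** Let $\omega$ be the constant one-form dual to $e$, and put $f=e\cdot u=\omega(X)$. Then $\int f\,\mu=\int\omega\wedge d\beta=0$. So $u$ has mean zero, and $D_\kappa(e)\to G(f)$.

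Suppose $G(f)=0$. By (20), $v_t$ has weak $L^2$ limits $v^\pm$ along sequences $t\to\pm\infty$. Since $Xv_t=f-U(t)f$, mixing gives $Xv^\pm=f$. So $v^+-v^-$ is invariant, and hence constant.

Cartan's formula gives $dv_t=\omega-\varphi_{-t}^*\omega$. By (2), for $t>0$,
$$\|(\varphi_{\mp t}^*\omega)(Z_\pm)\|_{L^1}\le e^{-t\min a}\|\omega(Z_\pm)\|_{L^1}.$$
The right side is finite because $|Z_\pm|\le C/r$, and it tends to zero. Hence $Z_\pm v^\pm=\omega(Z_\pm)$ on $M\setminus K$.

The fields $X,Z_+,Z_-$ form a frame there, so $dv^+=\omega$ on $M\setminus K$. Every loop in $\mathbb T^3$ can be perturbed to avoid $K$. All periods of $\omega$ therefore vanish, and $e=0$.

**Proof of (b).** By (a), $G$ is not identically zero, so its null space is a proper closed subspace. Let $G(f)>0$. Constants may now depend on $f$. Write $P_{\le L}$ and $P_{>L}$ for the Fourier projections.

The function $\Theta^t=\int_0^tS(s)f\,ds$ solves the forced equation with zero initial data. By Theorem 1(c),
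$$\tfrac d{dt}\|\Theta^t\|^2\le2\langle f,\Theta^t\rangle\le C,\qquad\|P_{\le L}(\Theta_\kappa f-\Theta^t)\|\le CLe^{-\gamma t}.$$
Taking $t=\gamma^{-1}\log L$ gives $\|P_{\le L}\Theta_\kappa f\|^2\le C\log L$ for every $L\ge2$. Summing over dyadic shells gives
$$\|P_{>L}\Theta_\kappa f\|_{H^{-1}}\le CL^{-1/2}.$$

For the lower bound, note that $\|v_t\|_{H^1}\le Ce^{Ct}$. By (19) and (20),
$$\langle P_{\le L}\Theta_\kappa f,v_t\rangle=2tG(f)+O(1)+O\big((\kappa^{c_0}+L^{-1/2})e^{Ct}\big).$$
Let $L\le\kappa^{-1/2}$ and take $t=c\log L$, with $c$ so small that the last error is bounded. Since $\|v_t\|^2\le Ct$, Cauchy–Schwarz gives $\|P_{\le L}\Theta_\kappa f\|^2\ge c\log L$ for large $L$. ∎
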